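\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\P{{\bf P}}
\def\cO{\mathscr{O}}
\def\cE{\mathscr{E}}
\def\cF{\mathscr{F}}
\def\cL{\mathscr{L}}
\def\cP{\mathscr{P}}
\def\cS{\mathscr{S}}
\def\cT{\mathscr{T}}
\def\cU{\mathscr{U}}
\def\cV{\mathscr{V}}
\def\cW{\mathscr{W}}
\def\LL{\mathbb{L}}
\def\MM{\mathbb{M}}
\def\unit{{\bf 1}}
\def\bw#1{{\textstyle\bigwedge^{#1}}}
\DeclareMathOperator{\Gr}{\mathsf{Gr}}
\DeclareMathOperator{\CGr}{\mathsf{CGr}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Db}{D^b}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Bl}{Bl}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
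\newtheorem{prop}[lemm]{Proposition}

\begin{document}

\title{On zero-cycles and integral motives of Gushel--Mukai fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth complex Gushel--Mukai fourfold whose Kuznetsov component is the derived category of a K3 surface has an integral decomposition of the diagonal, and we compute its integral Chow motive. The decomposition exists under a weaker, $2$-adic, hypothesis, which also holds for a dense set of irrational Gushel--Mukai fourfolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $V_5$ be a complex vector space of dimension~5 and let $\CGr(2,V_5)$ be the cone over its Grassmannian of two-dimensional subspaces. By a Gushel--Mukai (GM) fourfold, we mean a smooth four-dimensional intersection
\begin{equation*}
X=\CGr(2,V_5)\cap\P(W)\cap Q\subset\P(\C\oplus\bw2V_5),
\end{equation*}
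where $\dim W=9$ and $Q\subset\P(W)$ is a quadric. We allow $\P(W)$ to pass through the vertex of the cone.

The derived category of $X$ is generated by four exceptional bundles and a K3 category $\Ku(X)$, the Kuznetsov component. We say that a projective K3 surface $S$ is \emph{associated} with $X$ if there is a Fourier--Mukai equivalence $\Ku(X)\simeq\Db(S)$. This happens on infinitely many divisors in the moduli space (\cite{PPZ}), and it was proposed as a criterion for the rationality of $X$ (\cite{KP,PPZ}).

There has been much recent progress in the absence of a K3 surface. A very general GM fourfold is irrational (\cite{BMP}), and so is a very general one of discriminant $d$ when $d$ is not a sum of two squares (\cite{Fa}). Much less is known in the presence of a K3 surface. Rationality constructions are available for the divisors of discriminants 10 and 20 (\cite{DIM,HS}) and for some families of higher codimension. For the other divisors, it was, to our knowledge, not even known whether $X$ passes the basic test for stable rationality: that $\CH_0(X)$ be \emph{universally trivial}. This means that $\CH_0(X_L)=\Z$ for all fields $L\supset\C$ or, equivalently, that the diagonal of $X$ has a decomposition with integral coefficients.

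We prove that all GM fourfolds with an associated K3 surface pass this test, and that only the prime 2 matters. More precisely (Theorem~\ref{theorem:main} and its corollaries), $\CH_0(X)$ is universally trivial whenever the algebraic Mukai lattice of $\Ku(X)$ contains a hyperbolic plane after tensoring with the $2$-adic integers. This includes
\begin{itemize}
\item all $X$ with $\Ku(X)\simeq\Db(S,\alpha)$, where $\alpha$ is a Brauer class of odd order (possibly trivial) on a K3 surface $S$;
\item all $X$ of discriminant $d\equiv2$, $4$, or $10\pmod{16}$.
\end{itemize}
Combined with \cite{Fa}, this shows that irrational GM fourfolds with universally trivial $\CH_0$ are dense in the moduli space.

As an application, we prove (Theorem~\ref{theorem:motive}) that when $S$ is associated with $X$, there is an isomorphism of \emph{integral} Chow motives
\begin{equation}\label{eq:intro}
\MM(X)\simeq\unit\oplus(\MM(S)\otimes\LL)\oplus\LL^2\oplus\LL^2\oplus\LL^4 .
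\end{equation}
The question of such an integral formula was raised by Debarre and Kuznetsov in \cite{DK3}, for the GM sixfolds dual to K3 surfaces of degree 10. With rational coefficients, comparisons of this kind were obtained for cubic fourfolds in \cite{Bu,FV} and for generalized partner or dual GM varieties in \cite{FM}. Rational coefficients do not see the obstruction to stable rationality, whereas \eqref{eq:intro} forces it to vanish.

The closest earlier result is Voisin's theorem that cubic fourfolds of discriminant not divisible by 4 have universally trivial $\CH_0$ (\cite[Theorem~5.6]{V}). We borrow from it the idea of counting, modulo 2, the chords of a surface. A GM fourfold is an intersection of quadrics, so a chord has no third point. To get one, we project $X$ from its own generic point $x$. The quartic del Pezzo surfaces through $x$ become a family of cubic surfaces over a plane, and a surface $\Sigma\subset X$ becomes a multisection. The third points on the chords of this multisection form a new two-dimensional cycle. We compute its intersection number with a second surface and show that this number kills the class of $x$ modulo constant points.

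Our method says nothing about a very general GM fourfold, nor about a very general one of discriminant $d\equiv0$, $8$, or $12\pmod{16}$. It also does not prove stable rationality.

Section~\ref{section:cubics} contains the construction of the family of cubic surfaces. In Section~\ref{section:relations}, we use conics and chords to produce relations for the generic point. In Section~\ref{section:main}, we deduce the results on zero-cycles and then those on motives.

\section{GM fourfolds and their families of cubic surfaces}
\label{section:cubics}

\subsection{Surfaces on a GM fourfold}

Let $X$ be a GM fourfold and let $\cU\subset V_5\otimes\cO_X$ be the pullback of the tautological bundle. We set
\begin{equation*}
h:=c_1(\cU^\vee),\qquad\sigma_{1,1}:=c_2(\cU^\vee),\qquad\sigma_2:=c_2(V_5/\cU)=h^2-\sigma_{1,1}.
\end{equation*}
We use the following standard facts (see \cite{DIM,DK1,DK2}). The variety $X$ is an intersection of quadrics which spans $\P(W)$ and contains lines. Its integral cohomology is torsion-free and vanishes in odd degrees. We have $\Pic(X)=H^2(X,\Z)=\Z h$, $b_4(X)=24$, and
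\begin{equation}\label{eq:chern}
\sigma_{1,1}^2=\sigma_{1,1}\cdot\sigma_2=2,\qquad\sigma_2^2=4,\qquad c_1(X)=2h,\qquad c_2(X)=3h^2+\sigma_{1,1}.
\end{equation}
Since $X$ is Fano, $\CH_0(X)=\Z o$, where $o$ is any point of $X(\C)$.

Let $A(X)\subset H^4(X,\Z)$ be the lattice of Hodge classes. All its elements are classes of integral algebraic cycles (\cite[Corollary~1.2]{P}). For $\sigma\in H^4(X,\Z)$, we put
\begin{equation*}
a(\sigma):=\sigma\cdot\sigma_{1,1},\qquad m(\sigma):=\sigma\cdot\sigma_2,\qquad n(\sigma):=\sigma\cdot h^2=a(\sigma)+m(\sigma).
\end{equation*}
The fourth Wu class of $X$ is $c_1^2+c_2\equiv\sigma_2\pmod2$, hence
\begin{equation}\label{eq:wu}
\sigma^2\equiv m(\sigma)\pmod 2.
\end{equation}
Let $\Lambda\subset H^4(X,\Z)$ be the orthogonal of $\sigma_{1,1}$ and $\sigma_2$, and let $\bar\sigma\in\Lambda^\vee$ be the orthogonal projection of $\sigma$. The Gram determinant of $(\sigma_{1,1},\sigma_2,\sigma)$ is
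\begin{equation}\label{eq:disc}
d(\sigma):=4\bar\sigma^2=4\sigma^2-2a(\sigma)^2-2\bigl(m(\sigma)-a(\sigma)\bigr)^2 .
\end{equation}
One says that $X$ has \emph{discriminant} $d$ if $d=d(\sigma)$ for some $\sigma\in A(X)$ such that these three classes span a primitive sublattice of rank 3.

Call a surface $\Sigma\subset X$ \emph{good} if it is smooth (possibly disconnected) and the lines of $X$ that meet $\Sigma$ do not cover $X$. The next lemma is an instance of Kleiman's smoothing construction (\cite{Kl}).

\begin{lemm}\label{lemma:good}
For any $\sigma\in A(X)$, there is a good surface whose class is in $\sigma+\Z h^2$.
\end{lemm}

\begin{proof}
The lines through a general point $x_0\in X(\C)$ are free and their normal bundles have degree~0, hence are trivial. These lines are therefore finite in number. Let $C$ be their union together with $x_0$.

Since $\sigma$ is algebraic, there is a class in $K_0(X)$ with $c_1=0$ and $c_2=\sigma$. After adding copies of a line bundle and twisting, it becomes the class of a globally generated bundle $E$ of rank $r\ge2$ with $0\ne c_2(E)\in\sigma+\Z h^2$. Consider the degeneracy locus of $r-1$ general sections of $E$. The next degeneracy locus has expected codimension 6. So, by Kleiman's transversality theorem, we obtain a smooth surface of class $c_2(E)$ disjoint from $C$. No line that meets it passes through $x_0$.
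\end{proof}

\subsection{The cubic surfaces}

Let $k:=\C(X)$ and let $x\in X(k)$ be the generic point. In this subsection, we work over $k$. Let $C_x\subset X_k$ be the union of $x$ and of the lines of $X$ through $x$. If $\Sigma$ is a good surface, $\Sigma_k$ is disjoint from $C_x$.

Let $\Pi\simeq\P^2_k$ be the plane of hyperplanes $V\subset V_5$ that contain $\cU_x$. Denote by $\zeta$ its hyperplane class and by $\cV$ the tautological rank-4 bundle, so that $V_5/\cV\simeq\cO(\zeta)$. Let
\begin{equation*}
\cS:=\{(y,V)\mid\cU_y\subset V\}\subset X_k\times\Pi
\end{equation*}
be the zero scheme of the natural section of $\cU^\vee(\zeta)$. Its fiber $\cS_V$ lies in $\P(\cW_V)$, where $\cW_V:=W\cap(\C\oplus\bw2V)$. It is cut out there by two quadrics: the restriction $q_1$ of $Q$ and the Pl\"ucker quadric $q_2$ of $\Gr(2,V)$.

\begin{lemm}\label{lemma:w}
The spaces $\cW_V$ form a subbundle $\cW\subset W\otimes\cO_\Pi$ of rank $5$, with Chern class $c(\cW)=1-3\zeta+5\zeta^2$. Each $\cS_V$ is a surface.
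\end{lemm}

\begin{proof}
We have $5\le\dim\cW_V\le7$, so $\cS_V$ lies in two distinct hyperplane sections of $X$. These are integral because $\Pic(X)=\Z h$. Thus $\dim\cS_V\le2$, which forces $\dim\cW_V=5$ and $\dim\cS_V=2$. Now $\cW_V$ is the kernel at $V$ of the contraction map $W\otimes\cO\to\cV(\zeta)$. This map is therefore surjective and $c(\cW)=(1+2\zeta)/(1+\zeta)^5$.
\end{proof}

The point $x$ defines a trivial line subbundle of $\cW$. We set $P:=\P_\Pi(\cW/x)$, a $\P^3$-bundle over $\Pi$, and $\eta:=c_1(\cO_P(1))$. Locally on $\Pi$, choose a complement to $x$ in $\cW$ and write
\begin{equation*}
q_i(tx+u)=t\,l_i(u)+r_i(u),
\end{equation*}
with $l_i$ linear and $r_i$ quadratic. The cubic form
\begin{equation*}
f:=l_1r_2-l_2r_1
\end{equation*}
does not depend on the complement and defines a section of a line bundle on $P$. Let $D\subset P$ be its zero scheme and let $D^\circ\subset D$ be the open subscheme where $(l_1,l_2)\ne(0,0)$.

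\begin{lemm}\label{lemma:projection}
The projection from $x$ is an isomorphism $\cS\smallsetminus(C_x\times\Pi)\simeq D^\circ$.
\end{lemm}

\begin{proof}
A point $tx+u\ne x$ of $\cS_V$ satisfies $l_1(u)=l_2(u)=0$ if and only if the line that joins it to $x$ lies in $X$. Where $l_1$, say, is invertible, the ideal $(q_1,q_2)$ equals $(t+r_1/l_1,f)$.
\end{proof}

We denote by $\varepsilon\colon D^\circ\to X_k$ the resulting morphism; it satisfies $\varepsilon^*h=\eta$. Collinear triples in $D^\circ$ all have the same class in $X$.

\begin{lemm}\label{lemma:triple}
Let $L\supset k$ be a field, let $V\in\Pi(L)$, and let $\lambda\subset P_V$ be a line defined over~$L$. If $\theta\subset\lambda\cap D^\circ$ is a subscheme of length $3$, we have
\begin{equation*}
x+\varepsilon_*[\theta]=4o\quad\text{in }\CH_0(X_L).
\end{equation*}
\end{lemm}

\begin{proof}
Let $E\subset\P(\cW_V)$ be the plane through $x$ that projects onto $\lambda$ and set $Z:=E\cap\cS_V$. The refined product $E\cdot\cS_V\in\CH_0(Z)$ has degree 4 and its image in $\CH_0(X_L)$ is $h^2\cdot\sigma_{1,1}=4o$. We show that it equals $x+\varepsilon_*[\theta]$.

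Assume that $l_1$ and $l_2$ are independent on $\lambda$. Then $x$ is an isolated reduced point of $Z$ and, by Lemma~\ref{lemma:projection}, $Z\smallsetminus\{x\}\simeq\lambda\cap D$. The latter scheme is either $\theta$ or $\lambda\simeq\P^1_L$. In the first case, the intersection is proper and the claim is clear. In the second case, the part of $E\cdot\cS_V$ carried by $\lambda$ has degree~3, hence is equivalent to $[\theta]$.

Otherwise, we may assume that $l_2$ vanishes on $\lambda$. Then $l_1$ is invertible on $\theta$, so the quadratic form $r_2$ vanishes on $\theta$, hence on $\lambda$. Thus $Z$ is the conic $\{q_1=0\}\subset E$, of which $x$ is a smooth rational point. It is either $\P^1_L$ or a union of two lines defined over $L$. In both cases, its zero-cycles are classified by their degree.
\end{proof}

\section{Relations for the generic point}
\label{section:relations}

The group $\CH_0(X)$ is universally trivial if and only if $x=o$ in $\CH_0(X_k)$ (see the introduction of \cite{V}). In this section, we construct elements of the ideal
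\begin{equation*}
I:=\{N\in\Z\mid N(x-o)=0\text{ in }\CH_0(X_k)\}.
\end{equation*}

\subsection{Constant surfaces and conics}

We first show that points of surfaces defined over $\C$ can be neglected. The argument follows that of \cite[Corollary~2.2]{V}.

\begin{lemm}\label{lemma:surface}
Let $Y\to X$ be a morphism from a smooth projective complex surface. The image of $\CH_0(Y_k)\to\CH_0(X_k)$ is $\Z o$.
\end{lemm}

\begin{proof}
We may assume that $Y$ is connected. A class in $\CH_0(Y_k)$ is the restriction of some $\Gamma\in\CH^2(X\times Y)$ to the generic fiber over $X$. Let $\ell\subset X$ be a line and let $y\in Y(\C)$. By the K\"unneth formula, the cycle
\begin{equation*}
\Gamma_0:=\Gamma-X\times\Gamma_*(o)-h\times\Gamma_*(\ell)-\Gamma^*(y)\times Y
\end{equation*}
vanishes in $H^4(X\times Y,\Z)$. The three subtracted terms contribute only a multiple of $o$ to $\CH_0(X_k)$.

We now use two results of Bloch and Srinivas (\cite[Proposition~1 and Theorem~1]{BS}). First, since $\CH_0(X\times Y)$ is supported on a surface, homological and algebraic equivalence agree on $\CH^2(X\times Y)$. So $\Gamma_0$ belongs to the divisible group of algebraically trivial cycles. Second, since $\CH_0(X)=\Z$, a multiple of the diagonal of $X$ decomposes, so the degree-zero part of $\CH_0(X_k)$ has finite exponent. The image of $\Gamma_0$ in it is therefore zero.
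\end{proof}

\begin{prop}\label{prop:conics}
For any $\sigma\in A(X)$, we have $m(\sigma)\in I$. In particular, $2\in I$.
\end{prop}

\begin{proof}
By linearity, we may assume that $\sigma$ is the pushforward of the fundamental class of a smooth projective surface $Y\to X$. On $Y_k\times\P(\cU_x)$, the rank-3 bundle $(V_5/\cU)\boxtimes\cO(1)$ has a natural section which vanishes at the pairs $(y,v)$ with $v\in\cU_x\cap\cU_y$. Its localized top Chern class is a zero-cycle of degree $m(\sigma)$ supported on such pairs.

Let $(y,v)$ be such a pair, with residue field $L$. The linear space $\P(W\cap(\C\oplus(v\wedge V_5)))$ has dimension at least 2, lies in the cone over the Grassmannian, and contains $x$ and the image of $y$. A plane in it through these two points either lies in $X$ or meets $X$ in a conic. Two rational points of a plane conic, even a singular one, are rationally equivalent. Hence $x=y$ in $\CH_0(X_L)$.

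Pushing forward to $X_k$ and summing, we see that $m(\sigma)x$ comes from $\CH_0(Y_k)$, and we conclude by Lemma~\ref{lemma:surface}. Finally, $m(\sigma_{1,1})=2$.
\end{proof}

\subsection{The chords of a surface}

Let $\Sigma\subset X$ be a good surface of class $\sigma$. We write $a=a(\sigma)$, $n=n(\sigma)$, and $\kappa=h\cdot K_\Sigma$. For a bundle $E$ on $X$, let $E^{[2]}$ be the tautological bundle on the Hilbert square $\Sigma^{[2]}$, with fiber $H^0(\xi,E\vert_\xi)$ at $\xi$. Let
\begin{equation*}
\cT:=\{(\xi,V)\mid\xi\subset\cS_V\}\subset\Sigma_k^{[2]}\times\Pi
\end{equation*}
be the zero scheme of the natural section of the rank-4 bundle $(\cU^\vee)^{[2]}(\zeta)$, and let $\gamma\in\CH_2(\cT)$ be its localized top Chern class. We use refined intersection products (\cite{Fu}) throughout, so no transversality is needed.

The line spanned by $\xi\subset\Sigma$ does not contain $x$: otherwise, it would meet $X$ in length at least 3, hence lie in $C_x$. The rank-2 bundle $\cP:=(\cO(h)^{[2]})^\vee$ is therefore, on $\cT$, a subbundle of $\cW/x$. We obtain a family of lines
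\begin{equation*}
\cT\xleftarrow{\ \pi\ }\cL:=\P_\cT(\cP)\xrightarrow{\ p\ }P.
\end{equation*}
The universal subscheme $\Xi\subset\cL$ is a relative Cartier divisor of degree 2. By Lemma~\ref{lemma:projection}, $p$ maps $\Xi$ to $D^\circ$, and $\varepsilon\circ p$ is the natural map $\Xi\to\Sigma_k$.

\begin{lemm}\label{lemma:numbers}
We have $(\varepsilon p)_*(\Xi\cdot\pi^*\gamma)=(a-1)[\Sigma_k]$. Moreover, if we write $c(\cP)^{-1}=1+s_1+s_2+\cdots$, the degrees $N_0$, $N_1$, $N_2$ of the classes $\zeta^2$, $\zeta s_1$, $s_2$ on $\gamma$ are given by
\begin{align*}
2N_0&=a^2-a,\\
2N_1&=2na-3n-2a-\kappa,\\
2N_2&=n^2+2na-10n-a-4\kappa-\sigma^2.
\end{align*}
\end{lemm}

\begin{proof}
We compute on the double cover $\Bl_\Delta(\Sigma\times\Sigma)\to\Sigma^{[2]}$, which is also the universal subscheme. Let $e$ be the exceptional divisor, and let the indices 1 and 2 denote pullbacks from the two factors. The pushforwards of $e$, $e^2$, $e^3$, $e^4$ to $\Sigma\times\Sigma$ are
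\begin{equation*}
0,\qquad-\Delta,\qquad\Delta_*K_\Sigma,\qquad\Delta_*(c_2(\Sigma)-K_\Sigma^2).
\end{equation*}
The pullback of $E^{[2]}$ is an extension of $E_1$ by $E_2(-e)$. Set $g:=c_2(\cU^\vee(\zeta))=\sigma_{1,1}+h\zeta+\zeta^2$. The classes $\gamma$, $s_1$, $s_2$ then pull back to
\begin{equation*}
g_1\bigl(g_2-(h+2\zeta)e+e^2\bigr),\qquad h_1+h_2-e,\qquad h_1^2+h_1h_2+h_2^2-3he+e^2,
\end{equation*}
where we drop indices in multiples of $e$. On $\Sigma\times\Pi$, we have
\begin{equation*}
g\cdot[\mathrm{pt}\times\Pi]=1,\quad g\zeta^2=a,\quad gh\zeta=gh^2=n,\quad g^2=2a+n,\quad g\zeta K_\Sigma=ghK_\Sigma=\kappa.
\end{equation*}
The product of the pullback of $\gamma$ with the class of a point of the first factor is thus $a-1$, which proves the first claim. Collecting the powers of $e$, we also obtain
\begin{align*}
2N_0&=a^2-g\zeta^2,\\
2N_1&=2na-g\zeta(3h+2\zeta)-g\zeta K_\Sigma,\\
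2N_2&=2na+n^2-g(6h^2+6h\zeta+g)-g(4h+2\zeta)K_\Sigma+c_2(\Sigma)-K_\Sigma^2 .
\end{align*}
Finally, $\sigma^2$ is the second Chern number of the normal bundle of $\Sigma$, so \eqref{eq:chern} gives
\begin{equation*}
c_2(\Sigma)-K_\Sigma^2=3n+a+2\kappa-\sigma^2 .
\end{equation*}
Substituting these values proves the lemma.
\end{proof}

We will need the two integers
\begin{equation}\label{eq:uv}
\begin{aligned}
\mu&:=N_2-3N_1+5N_0=\tfrac12\bigl(n^2-4na+5a^2-n-\kappa-\sigma^2\bigr),\\
\nu&:=N_1-2N_0=\tfrac12\bigl(2na-2a^2-3n-\kappa\bigr).
\end{aligned}
\end{equation}

\begin{prop}\label{prop:chords}
For any good surface $\Sigma'\subset X$, of class $\sigma'$, we have
\begin{equation*}
(1-a)\,\sigma\cdot\sigma'+\mu\,a(\sigma')+\nu\,n(\sigma')\in I.
\end{equation*}
\end{prop}

\begin{proof}
The section $p^*f$ vanishes on $\Xi$. It is therefore the product of an equation of $\Xi$ with a section of a line bundle of degree 1 on the fibers of $\pi$. Let $R\subset\cL$ be the zero scheme of this last section. Viewing $D$, $\Xi$, and $R$ as pseudo-divisors, we have
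\begin{equation}\label{eq:residual}
p^*D\cdot\pi^*\gamma=\Xi\cdot\pi^*\gamma+R\cdot\pi^*\gamma\quad\text{in }\CH_2(p^{-1}(D)).
\end{equation}

Since $\Sigma'$ is good, $B:=\varepsilon^{-1}(\Sigma'_k)\subset D^\circ$ is isomorphic to $\cS\cap(\Sigma'_k\times\Pi)$, hence is proper over~$k$. For any scheme $Z$ proper over $D$, restriction to the preimage of $D^\circ$, followed by the refined Gysin map of $\Sigma'\subset X$, defines a map
\begin{equation*}
j^!\colon\CH_i(Z)\to\CH_{i-2}(Z\times_DB)
\end{equation*}
compatible with proper pushforwards. Consider the zero-cycle
\begin{equation*}
\beta:=j^!(R\cdot\pi^*\gamma)\in\CH_0(R\times_DB).
\end{equation*}

A closed point of $R\times_DB$ with residue field $L$ consists of a pair $(\xi,V)$ and a point $w\in B$ on the corresponding line $\lambda\subset P_V$, such that $f$ vanishes on the divisor $\xi+w$ of~$\lambda$. This divisor lies in $D^\circ$, so Lemma~\ref{lemma:triple} gives
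\begin{equation*}
x=4o-[\xi]-\varepsilon(w)\quad\text{in }\CH_0(X_L),
\end{equation*}
where $\xi\subset\Sigma_L$ and $\varepsilon(w)\in\Sigma'_L$. Pushing forward to $X_k$ and using Lemma~\ref{lemma:surface}, we obtain $[L:k]\in I$. It follows that $\deg\beta\in I$.

It remains to compute $\deg\beta$ from \eqref{eq:residual}. By Lemma~\ref{lemma:numbers},
\begin{equation}\label{eq:xi}
\deg j^!(\Xi\cdot\pi^*\gamma)=(a-1)\,\sigma\cdot\sigma'.
\end{equation}
Since $P$ is smooth, $\alpha:=p_*\pi^*\gamma\in\CH^2(P)$ acts as an operational class, and it commutes with $j^!$ and with intersection with $D$ (\cite[Chapter~17]{Fu}). Thus
\begin{equation*}
\deg j^!(p^*D\cdot\pi^*\gamma)=\deg j^!(D\cdot\alpha)=\deg\bigl(\alpha\cap j^![D]\bigr).
\end{equation*}
By Lemmas~\ref{lemma:w} and~\ref{lemma:projection}, $j^![D]\in\CH_2(B)$ is the localized top Chern class of $\cU^\vee(\zeta)$ on $\Sigma'_k\times\Pi$. The degrees of $\zeta^2$, $\zeta\eta$, $\eta^2$ on it are therefore $a(\sigma')$, $n(\sigma')$, $n(\sigma')$.

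To find $\alpha$, set $\cF:=(\cW/x)/\cP$. By Lemma~\ref{lemma:w}, this rank-2 bundle on $\cT$ has Chern classes
\begin{equation*}
c_1(\cF)=s_1-3\zeta,\qquad c_2(\cF)=s_2-3\zeta s_1+5\zeta^2 .
\end{equation*}
The projective subbundle $\cL\subset\cT\times_\Pi P$ is the zero scheme of a regular section of $\cF(\eta)$. Pushing forward to $P$ the product of $\gamma$ with $c_2(\cF)+c_1(\cF)\eta+\eta^2$, we get
\begin{equation*}
\alpha=\mu\,\zeta^2+(N_1-3N_0)\,\zeta\eta+N_0\,\eta^2 .
\end{equation*}
Hence $\deg(\alpha\cap j^![D])=\mu\,a(\sigma')+\nu\,n(\sigma')$. Subtracting \eqref{eq:xi} gives the result.
\end{proof}

\section{Zero-cycles and motives}
\label{section:main}

\subsection{Zero-cycles}

The relations of Section~\ref{section:relations} now give our main theorem.

\begin{theo}\label{theorem:main}
Let $X$ be a GM fourfold. Assume that one of the following holds:
\begin{itemize}
\item[\rm(a)] there is $\sigma\in A(X)$ with $\sigma^2$ odd;
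\item[\rm(b)] there is $\sigma\in A(X)$ with $a(\sigma)$ odd and $\sigma^2\equiv2\pmod4$;
\item[\rm(c)] there are $\sigma,\sigma'\in A(X)$ with $a(\sigma)$ and $a(\sigma')$ even and $\sigma\cdot\sigma'$ odd.
\end{itemize}
Then $\CH_0(X)$ is universally trivial.
\end{theo}

\begin{proof}
Since $2\in I$, it is enough to find an odd element of $I$. In case (a), it is provided by Proposition~\ref{prop:conics} and \eqref{eq:wu}.

We may therefore assume that the lattice $A(X)$ is even, so that $m$ is even and $n\equiv a\pmod2$ on $A(X)$. We claim that for all $\sigma,\sigma'\in A(X)$,
\begin{equation}\label{eq:parity}
\bigl(a(\sigma)+1\bigr)\,\sigma\cdot\sigma'+a(\sigma')\,\frac{\sigma^2}2\ \in\ I.
\end{equation}
This integer is odd in case (c), and in case (b) if we take $\sigma'=\sigma$. So the claim proves the theorem.

We have $a(h^2)=4$ and $h^4=10$. Adding $h^2$ to $\sigma$ changes each of the two terms of \eqref{eq:parity} by $(a(\sigma)+1)a(\sigma')$ modulo 2. Adding $h^2$ to $\sigma'$ changes each term by an even number. By Lemma~\ref{lemma:good}, we may thus assume that $\sigma$ and $\sigma'$ are the classes of good surfaces.

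Set $m=n-a$. The adjunction formula gives $\kappa\equiv n\pmod2$, so \eqref{eq:uv} yields
\begin{equation*}
\mu+\nu=\tfrac12(m^2-\sigma^2)+a^2-2n-\kappa\equiv\tfrac12\sigma^2\pmod2 .
\end{equation*}
Since $n(\sigma')\equiv a(\sigma')\pmod 2$, the element of $I$ given by Proposition~\ref{prop:chords} has the same parity as \eqref{eq:parity}.
\end{proof}

\begin{coro}\label{coro:disc}
If some $\sigma\in A(X)$ satisfies $d(\sigma)\equiv2\pmod4$ or $d(\sigma)\equiv4\pmod{16}$, then $\CH_0(X)$ is universally trivial. In particular, this holds for every GM fourfold of discriminant $d\equiv2$, $4$, or $10\pmod{16}$.
\end{coro}

\begin{proof}
If $m(\sigma)$ is odd, we are in case (a). Otherwise, $\sigma^2$ is even. Formula \eqref{eq:disc} then gives $d(\sigma)\equiv0\pmod8$ when $a(\sigma)$ is even, and $d(\sigma)\equiv4\sigma^2-4\pmod{16}$ when $a(\sigma)$ is odd. So we are in case (b).
\end{proof}

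The Mukai lattice $\widetilde H$ of $\Ku(X)$ is an even unimodular lattice with a Hodge structure of weight 2. It contains two orthogonal Hodge classes $\lambda_1$, $\lambda_2$ of square 2, and there is an isomorphism $\langle\lambda_1,\lambda_2\rangle^\perp\simeq\Lambda$ which respects the Hodge structures, up to a Tate twist, and changes the sign of the form (\cite[Proposition~3.1]{Pe}). A Fourier--Mukai equivalence $\Ku(X)\simeq\Db(S,\alpha)$ identifies $\widetilde H$ with the Mukai lattice of the twisted K3 surface $(S,\alpha)$ (see \cite{Pe,PPZ}). Let $N(X)\subset\widetilde H$ be the lattice of Hodge classes.

\begin{coro}\label{coro:k3}
If $N(X)\otimes\Z_2$ contains a hyperbolic plane, $\CH_0(X)$ is universally trivial. This is the case when $\Ku(X)\simeq\Db(S,\alpha)$ with $\alpha$ of odd order, and in particular when $X$ has an associated K3 surface.
\end{coro}

\begin{proof}
By approximation, there are $w,w'\in N(X)$ with $w^2\equiv w'^2\equiv0\pmod4$ and $(w,w')$ odd. Set $b_i:=(w,\lambda_i)$ and $b_i':=(w',\lambda_i)$. The projection of $w$ to $\Lambda\otimes\Q$ is a Hodge class in~$\Lambda^\vee$. Since $H^4(X,\Z)$ is unimodular, it equals $\bar\sigma$ for some $\sigma\in A(X)$, and
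\begin{equation*}
d(\sigma)=2(b_1^2+b_2^2)-4w^2 .
\end{equation*}
If $b_1$ or $b_2$ is odd, Corollary~\ref{coro:disc} applies. The same goes for $w'$. If all four numbers are even, the projections of $w$ and $w'$ are Hodge classes $\sigma,\sigma'\in\Lambda$, and
\begin{equation*}
\sigma\cdot\sigma'=\tfrac12(b_1b_1'+b_2b_2')-(w,w')
\end{equation*}
is odd. This is case (c) of Theorem~\ref{theorem:main}.

If $\alpha$ has odd order $r$, choose for it a $B$-field $b\in\frac1rH^2(S,\Z)$. The Hodge classes $(0,0,1)$ and $(r,rb,0)$ have odd pairing and the first is isotropic. They span a hyperbolic plane over~$\Z_2$.
\end{proof}

\begin{coro}
Every GM fourfold has arbitrarily small deformations which are irrational and have universally trivial $\CH_0$.
\end{coro}

\begin{proof}
There is a class $\sigma_0\in H^4(X,\Z)$ with $d(\sigma_0)=42$ (\cite[Section~6]{DIM}). For $\sigma\in\sigma_0+18\Lambda$, we have $d(\sigma)\equiv42\pmod{72}$, and the points $[\bar\sigma]$ are dense in $\P(\Lambda\otimes\R)$. Any nonempty open subset of the period domain therefore meets one of the hyperplanes~$\bar\sigma^\perp$. The local period map is a submersion (\cite[Theorem~4.4]{DIM}), so $X$ has arbitrarily small deformations $X'$ which are very general among those for which such a $\sigma$ is a Hodge class.

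By Corollary~\ref{coro:disc}, $\CH_0(X')$ is universally trivial. The discriminant of $X'$ differs from $d(\sigma)$ by a square factor, so it is divisible by 3 exactly once and is not a sum of two squares. By \cite[Theorem~5.1 and Corollary~5.2]{Fa}, a very general GM fourfold of such a discriminant is irrational.
\end{proof}

\subsection{Motives}

We use contravariant Chow motives with integral coefficients, so that
\begin{equation*}
\Hom(\MM(Y)\otimes\LL^i,\MM(Z)\otimes\LL^j)=\CH^{\dim Y+i-j}(Y\times Z).
\end{equation*}
Let $\ell\subset X$ be a line. The cycles $o\times X$, $\ell\times h$, $h\times\ell$, $X\times o$ are orthogonal projectors. Their complement $\varpi$ is symmetric and defines a motive $M$, with realization $H^4(X,\Z)$, such that
\begin{equation}\label{eq:ck}
\MM(X)=\unit\oplus\LL\oplus M\oplus\LL^3\oplus\LL^4 .
\end{equation}
A cycle on a product is called \emph{decomposable} if it is a sum of exterior products of cycles.

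\begin{lemm}\label{lemma:torsion}
Assume that $\CH_0(X)$ is universally trivial. Then $\End(M)$ is torsion-free and, for any K3 surface $S$ and any $i\le2$, all elements of $\CH^i(S\times X)$ are decomposable.
\end{lemm}

\begin{proof}
We have $\Delta_X=o\times X+Z$, where no component of $Z$ dominates the second factor. Resolve the image of each component in that factor and, if needed, multiply it by a projective space. We obtain a smooth projective threefold $Y$ (possibly disconnected), a morphism $\iota\colon Y\to X$, and a cycle $\Theta\in\CH^3(X\times Y)$ such that $Z=\iota_*\circ\Theta$. The identity of $M$ thus factors as
\begin{equation}\label{eq:factor}
M\xrightarrow{\ \Theta\ }\MM(Y)\otimes\LL\xrightarrow{\ \varpi\circ\iota_*\ }M .
\end{equation}
Every class in $\CH^i(\MM(S)\otimes M)$ is therefore the image of a class in $\CH^{i-1}(S\times Y)$ under a correspondence acting on the second factor. For $i\le2$, the latter class is decomposable because $H^1(S,\Z)=0$. Together with \eqref{eq:ck}, this proves the second claim.

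By \eqref{eq:factor} and its transpose, the correspondence $\Theta\times\Theta$ maps $\End(M)\subset\CH^4(X\times X)$ injectively to $\CH^2(Y\times Y)$. We now use Bloch's map $\CH^i_{\rm tors}\to H^{2i-1}(-,\Q/\Z)$, which commutes with correspondences (\cite{Bl}) and is injective for $i=2$ by the Merkurjev--Suslin theorem (\cite{CSS}). Since $H^7(X\times X,\Q/\Z)=0$, every torsion element of $\End(M)$ maps to zero in $\CH^2(Y\times Y)$, hence is zero.
\end{proof}

\begin{theo}\label{theorem:motive}
Let $X$ be a GM fourfold with an associated K3 surface $S$. There is an isomorphism of integral Chow motives
\begin{equation*}
\MM(X)\simeq\unit\oplus(\MM(S)\otimes\LL)\oplus\LL^2\oplus\LL^2\oplus\LL^4 .
\end{equation*}
In particular, $\CH_1(X_L)\simeq\CH_0(S_L)$ for every field $L\supset\C$.
\end{theo}

\begin{proof}
By Corollary~\ref{coro:k3}, Lemma~\ref{lemma:torsion} applies to $X$. Using a point of $S$, write $\MM(S)=\unit\oplus M_S\oplus\LL^2$. We need to show that $M$ is isomorphic to
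\begin{equation*}
M':=(M_S\otimes\LL)\oplus\LL^2\oplus\LL^2 .
\end{equation*}

\smallskip\noindent\emph{Step 1: rational coefficients.}
Here we follow \cite{Hu,FV}. Over $\Q$, the Hodge classes split off Tate summands of $M$ and $M_S$. Let $p_X$ and $p_S$ be the symmetric projectors onto the complementary (transcendental) summands. The group $\CH^2(X)_\Q$ injects into cohomology, because $\CH_0(X)=\Z$ and $H^3(X,\Q)=0$ (\cite[Theorem~1]{BS}). Therefore,
\begin{equation}\label{eq:vanishing}
p_X\text{ kills }\CH^i(X)_\Q\text{ for }i\ne3,\qquad p_S\text{ kills }\CH^i(S)_\Q\text{ for }i\ne2.
\end{equation}
So, after composition on both sides with these projectors, a decomposable cycle on $S\times S$, $S\times X$, or $X\times X$ can only survive in codimension 4, 5, or 6 respectively.

Let $\cE$ be the kernel of the embedding $\Db(S)\to\Db(X)$ and let $\cE'$ be the kernel of its left adjoint. Their Mukai vectors $v$ and $v'$ are inhomogeneous rational correspondences. We have $v'\circ v=\Delta_S$. Moreover, $v\circ v'-\Delta_X$ is decomposable, since the complement of $\Ku(X)$ is generated by an exceptional collection.

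Let $\psi_i$ and $\psi'_i$ be the components of codimension $i$ of $\psi:=p_X\circ v\circ p_S$ and $\psi':=p_S\circ v'\circ p_X$. They vanish for $i\le2$ by Lemma~\ref{lemma:torsion} and \eqref{eq:vanishing}. The cycles $\Delta_X-p_X$ and $\Delta_S-p_S$ are decomposable, so $\psi'\circ\psi-p_S$ has pure codimension 4 and $\psi\circ\psi'-p_X$ has pure codimension~6. Taking the components of codimensions 2 and 4 respectively, we obtain
\begin{equation}\label{eq:inverse}
\psi_3'\circ\psi_3=p_S,\qquad\psi_3\circ\psi_3'=p_X .
\end{equation}

\smallskip\noindent\emph{Step 2: integral cycles.}
The group $\CH^i(S\times X)$ surjects onto the $i$th graded piece of the filtration of $K_0(S\times X)$ by codimension of support. By Lemma~\ref{lemma:torsion}, we can therefore subtract from $[\cE]$ a combination of exterior products and obtain a class supported in codimension~3. The Mukai vector of that class starts with an integral cycle $\Gamma\in\CH^3(S\times X)$, and \eqref{eq:vanishing} gives $\psi_3=p_X\circ\Gamma\circ p_S$. In the same way, $\psi'_3=p_S\circ\Gamma'\circ p_X$ for an integral cycle $\Gamma'$.

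\smallskip\noindent\emph{Step 3: the lattices.}
Let $H:=H^4(X,\Z)$ and $H':=H^2(S,\Z)\oplus\Z^2$ be the realizations of $M$ and $M'$. With the standard form on $\Z^2$, both are unimodular lattices of rank 24. Let $A\subset H$ and $A'\subset H'$ be the sublattices of Hodge classes, and let $T$ and $T'$ be their orthogonals. We extend $\Gamma$ and $\Gamma'$ by zero to morphisms between $M'$ and $M$. By \eqref{eq:inverse}, they induce mutually inverse isomorphisms
\begin{equation*}
T'\simeq T,\qquad H'/A'\simeq H/A,\qquad H'/(A'+T')\simeq H/(A+T)=:G.
\end{equation*}
Let $\rho$ be the Picard number of $S$. The groups $H/T$ and $H'/T'$ are free of rank $\rho+2$, whereas their common finite quotient $G$ is generated by $\rho$ elements.

Any two surjections $\Z^{\rho+2}\to G$ differ by an element of $\mathrm{SL}_{\rho+2}(\Z)$. Indeed, over each ring $\Z_p$, they differ by an automorphism, by uniqueness of projective covers. Its determinant can be made equal to 1, because the kernel contains a basis vector. One concludes by the surjectivity of $\mathrm{SL}_{\rho+2}(\Z)\to\mathrm{SL}_{\rho+2}(\Z/|G|)$.

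So there is an isomorphism $H'/T'\simeq H/T$ over $G$. We have $H=H/A\times_GH/T$, and similarly for $H'$. We thus obtain an isomorphism $\varphi\colon H'\to H$ which preserves the algebraic and transcendental sublattices, and agrees with $\Gamma$ on $T'$ and on $H'/A'$.

\smallskip\noindent\emph{Step 4: conclusion.}
The difference $\varphi-\Gamma$ belongs to $\Hom(H'/T',A)=A'\otimes A$. All classes in $A$ and $A'$ are algebraic, so we can add an integral decomposable cycle to $\Gamma$ and get a morphism $F\colon M'\to M$ which realizes $\varphi$. Similarly, we modify $\Gamma'$ into a morphism $F'\colon M\to M'$ which realizes $\varphi^{-1}$.

Over $\Q$, there are, by \eqref{eq:vanishing}, no nonzero morphisms in either direction between $\LL^2$ and the transcendental summands of $M$ and $M'$. So $F$ and $F'$ are block diagonal. Their transcendental blocks are $\psi_3$ and $\psi'_3$, and their Tate blocks are determined by their realizations. Hence $F$ and $F'$ are mutually inverse over $\Q$.

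Finally, $\End(M)$ is torsion-free by Lemma~\ref{lemma:torsion}. So is $\End(M')$, because $\Pic(S)$ and $\CH^2(S\times S)$ are torsion-free (for the latter, use Bloch's map and $H^3(S\times S,\Q/\Z)=0$). Therefore $F$ and $F'$ are mutually inverse over $\Z$.
\end{proof}

Lemma~\ref{lemma:torsion} and this proof also apply to a smooth cubic fourfold $X$ with an associated K3 surface $S$, with one copy of $\LL^2$ instead of two. Such a cubic has a discriminant not divisible by 4 (\cite[Theorem~1.1]{AT}), so \cite[Theorem~5.6]{V} replaces Corollary~\ref{coro:k3}, and its integral Hodge classes are algebraic (\cite[Corollary~1.2]{P}, a result due to Voisin). One obtains $\MM(X)\simeq\unit\oplus(\MM(S)\otimes\LL)\oplus\LL^2\oplus\LL^4$ with integral coefficients.

\end{document}
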